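\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\m}{\mathrm m}
\newcommand{\n}{\mathrm n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\EE}{\mathbb E}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Lorentzian Ricci limit spaces]{Volume convergence and the structure of Lorentzian Ricci limit spaces}
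\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study limits of $n$-dimensional globally hyperbolic spacetimes with timelike Ricci curvature bounded from below, under uniform convergence of the time separation functions. We show that a measured limit is rectifiable, that it has a single dimension $k\le n$, and that it is Minkowskian to first order at almost every point. If $k<n$, the volume measures tend to zero. If $k=n$, they converge to the Lorentzian volume of the limit. These are Lorentzian counterparts of theorems of Colding, Cheeger--Colding and Colding--Naber. We assume no symmetry, no doubling property, and no bound on sectional or spacelike Ricci curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Three results form the core of the theory of limits of Riemannian $n$-manifolds with a lower Ricci bound. Colding \cite{Col} proved that volume is continuous when the limit is again an $n$-manifold. Cheeger and Colding \cite{CC1} proved that every limit is rectifiable, and that a non-collapsed limit carries its natural volume. Colding and Naber \cite{CN} proved that the dimension is the same at almost every point. For the extension to $\mathsf{RCD}$ spaces see \cite{MN,DPG,BrSe}.

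For spacetimes the natural hypothesis is a lower Ricci bound in timelike directions. With lower bound zero, this is the strong energy condition. Several notions of Lorentzian Gromov--Hausdorff convergence are available \cite{MiS,MoS,BrSa,Ket}. Synthetic timelike Ricci bounds are known to be stable \cite{CM,Ket,MRS}, and there are pre-compactness theorems under further assumptions \cite{MoS,CGS,Ket}.

Much less is known about the limit spaces themselves. Ketterer \cite{Ket} introduced $\ell$-convergence and described the limits of generalized cones $-I\times_fX$ with a lower bound on the full Ricci tensor, including their tangent cones. He did so by applying the Riemannian theory to the fiber $X$. An almost splitting theorem under timelike sectional curvature bounds was proved in \cite{GGM}. We do not know of an earlier theorem on volume convergence, rectifiability or dimension of limits that assumes only a timelike Ricci bound. Here we prove all three.

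Throughout, $M_i$ are smooth globally hyperbolic spacetimes of dimension $n\ge2$ such that, for a fixed $K\ge0$,
\begin{equation}\label{eq:ric}
\ric^{M_i}(v,v)\ge-K\quad\text{for all unit timelike vectors }v .
\end{equation}
We write $M_i\to(Y,\tau,\m)$ if the time separation functions converge uniformly to $\tau$ and rescaled volume measures $\m_i=V_i^{-1}\vol_{M_i}$ converge to $\m$ (Definition \ref{def:conv}). This includes measured $\ell$-convergence with causally convex covers. The limit $Y$ may be any connected, separable, globally hyperbolic Lorentzian length space.

\smallskip
\paragraph{\bf A. Rectifiability and dimension}
Let $Q$ be a time-oriented quadratic form of signature $(+,-,\dots,-)$ on $\R^k$. We set $|\xi|_Q=Q(\xi)^{1/2}$ if $\xi$ is future timelike, and $|\xi|_Q=0$ otherwise. The Euclidean norm is $\|\xi\|$, and $\omega_k$ is the volume of a diamond of height one in $k$-dimensional Minkowski space.

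\begin{definition}\label{def:chart}
A \emph{$k$-chart} of $(Y,\tau,\m)$ consists of a compact set $E$ with $\m(E)>0$, a continuous injection $\Psi:E\to\R^k$, a continuous family $(Q_y)_{y\in E}$ of such forms, and a continuous function $\theta>0$ on $E$. We require the following, where $x,y\in E$, $\xi=\Psi(y)-\Psi(x)$, and the error terms are uniform as $\xi\to0$:
\begin{enumerate}
\item[(a)] $\Psi_\sharp(\m|_E)=\theta\,|\det Q|^{1/2}\mathcal L^k|_{\Psi(E)}$,
\item[(b)] $\tau(x,y)=|\xi|_{Q_y}+o(\|\xi\|)$,
\item[(c)] $\m(I(x,y))=\theta(y)\,\omega_k\,\tau(x,y)^k+o(\|\xi\|^k)$,
\item[(d)] there is $C$ such that $\|\xi\|\le C\xi_1$ whenever $x\ll y$.
\end{enumerate}
\end{definition}

Thus, near a density point of $E$, a diamond in $Y$ looks like a Minkowski diamond, up to a set of vanishing relative measure. The number $k$ and the weight $\theta$ do not depend on the chart (Lemma \ref{lem:intrinsic}).

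\begin{theorem}\label{th:1}
Assume \eqref{eq:ric} and $M_i\to(Y,\tau,\m)$. Then there is one integer $k\in\{1,\dots,n\}$ such that $\m$-almost all of $Y$ is covered by countably many $k$-charts. Their coordinates can be taken of the form $\Psi=(\tau(p_1,\cdot),\dots,\tau(p_k,\cdot))$.
\end{theorem}

\smallskip
\paragraph{\bf B. Volume convergence}
Measured convergence says nothing about the factors $V_i$. The next theorem shows that the limit space determines their limit.

\begin{theorem}\label{th:2}
In the situation of Theorem \ref{th:1} one of the following holds.
\begin{enumerate}
\item $k\le n-1$ and $V_i\to0$.
\item $k=n$, the weight $\theta$ is a.e.\ constant, and $V_i\to1/\theta$. Hence $\vol_{M_i}$ converges to the Lorentzian volume of $Y$, given in the charts by $|\det Q|^{1/2}\mathcal L^n$.
\end{enumerate}
\end{theorem}

For a smooth limit no assumption on measures is needed.

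\begin{theorem}\label{th:3}
Assume \eqref{eq:ric} and $M_i\to Y$, where $Y$ is a smooth, connected, globally hyperbolic spacetime of dimension $d$. Then $d\le n$. If $d=n$, then $\vol_{M_i}\to\vol_Y$. If $d<n$, then $\vol_{M_i}\to0$.
\end{theorem}

\begin{remark}
The first order description in Theorem \ref{th:1} is measure theoretic. We do not claim that blow-ups converge uniformly. For nonsmooth $Y$, we also do not claim that the limit volume is the Hausdorff-type measure of \cite{McS}.
\end{remark}

\smallskip
\paragraph{\bf C. Methods}
The Riemannian proofs rest on harmonic approximation and on volume doubling for balls. Neither is at hand in a spacetime.

In place of the first, we solve a prescribed mean curvature problem in $M_i\times S^1$. This gives time functions with $L^2$-bounded Hessian which agree with $\tau(p,\cdot)$, as precisely as we wish, along all extendable geodesics. The existence theory is Bartnik's \cite{Bar}. Elliptic equations were used for Lorentzian splitting in \cite{Gal,BGMOS}, and the extra dimension is borrowed from elliptic regularization \cite{HI}.

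In place of the second, we use couplings of minimal entropy. They satisfy a segment inequality in the sense of \cite{CC0} without any doubling assumption. The plan of proving constancy of the dimension by the flow of a Sobolev extension of a geodesic field comes from Bru\`e and Semola \cite{BrSe}; see also \cite{GM}.

\subsection{Overview}
Section \ref{sec:prel} fixes the setting. In Section \ref{sec:time} we construct the time functions, and in Section \ref{sec:seg} we prove the segment inequalities. Charts are constructed in Section \ref{sec:charts}. Section \ref{sec:dim} completes the proof of Theorem \ref{th:1}. Theorems \ref{th:2} and \ref{th:3} are proved in Section \ref{sec:vol}.

\section{Preliminaries}\label{sec:prel}

\subsection{Convergence}
Metrics have signature $(-,+,\dots,+)$. For a unit timelike vector $v$, $|\cdot|_v$ is the tensor norm of the positive definite form $g+2v^\flat\otimes v^\flat$.

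Let $Y$ be a connected, locally compact, separable metric space with a continuous function $\tau:Y\times Y\to[0,\infty)$. We write $x\ll y$ if $\tau(x,y)>0$, and we set $\tau_p=\tau(p,\cdot)$ and $I(p,q)=\{y:p\ll y\ll q\}$. We assume:
\begin{enumerate}
\item[(Y)] every neighborhood of a point $y$ contains points $p\ll y\ll q$ together with $I(p,q)$.
\end{enumerate}
Globally hyperbolic Lorentzian length spaces have continuous $\tau$ and satisfy (Y) \cite{KS}.

\begin{definition}\label{def:conv}
We write $M_i\to Y$ if there are Borel sets $U_i\subset M_i$, with $I(x,y)\subset U_i$ for $x,y\in U_i$, and Borel maps $\phi_i:U_i\to Y$ such that
\begin{enumerate}
\item $\sup_{x,y\in U_i}|\tau_{M_i}(x,y)-\tau(\phi_i(x),\phi_i(y))|\to0$,
\item every $y\in Y$ has a \emph{lift}, i.e.\ a sequence $y_i\in U_i$ with $\phi_i(y_i)\to y$. We then write $y_i\to y$.
\end{enumerate}
Measures on $M_i$ \emph{converge} if the images under $\phi_i$ of their restrictions to $U_i$ converge against $C_c(Y)$. We write $M_i\to(Y,\tau,\m)$ if moreover $\m_i=V_i^{-1}\vol_{M_i}$ converges to a Radon measure $\m$ of full support, for some $V_i>0$.
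\end{definition}

The reverse triangle inequality for chronological triples passes to $Y$. Suppose that $M_i$ converges in the (measured) $\ell$-sense of \cite{Ket}, with causally convex covers $U^j_i$ and a limit cover whose interiors exhaust $Y$. Then Definition \ref{def:conv} holds with $U_i=\overline{U^{j}_i}$, where $j=j(i)\to\infty$ slowly.

\begin{lemma}\label{lem:intrinsic}
If two charts meet in a set of positive measure, their dimensions agree, and their weights agree a.e.\ on the intersection.
\end{lemma}

\begin{proof}
In the first chart consider short line segments with a rational timelike direction. By (b), the points of the intersection on such a segment are chronologically ordered. By (d), the first coordinate of the second chart is monotone along it, and hence a.e.\ differentiable. So for a.e.\ $y$ in the intersection there are points $x\to y$ in the intersection with $\|\xi\|\le C\tau(x,y)$ in both charts. Now apply (c).
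\end{proof}

\subsection{The local setting}
Until the end of Section \ref{sec:dim} we assume $M_i\to(Y,\tau,\m)$. By (Y), any given point lies in a diamond $D=I(o_1^-,o_1^+)$, where $o_5^-\ll\dots\ll o_1^-\ll o_1^+\ll\dots\ll o_5^+$ and $I(o_5^-,o_5^+)$ is relatively compact. We denote a point and a chosen lift by the same letter, and we write $\tau$ also for $\tau_{M_i}$. In $M_i$ we set
\[
D_i=I(o_1^-,o_1^+),\qquad D_i^+=J(o_2^-,o_2^+),\qquad D_i'=I(o_3^-,o_3^+).
\]
Statements about $M_i$ are meant for large $i$, and constants $c,C>0$ never depend on $i$. The map $\phi_i$ sends $I(o_4^-,o_4^+)$ into a fixed compact set. Hence $\tau$ and the total mass of $\m_i$ are bounded on this diamond. The preimage of a compact subset of $D$ lies in $D_i$.

For compact $E\subset D$, we let $E_i$ be the preimage of the $\epsilon_i$-neighborhood of $E$. Here $\epsilon_i\to0$ so slowly that $\m_i|_{E_i}\to\m|_E$.

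\subsection{Comparison estimates}
For the following facts on smooth spacetimes see \cite{BEE}. All statements have time-reversed versions.

A \emph{ray} from $p$ is a future directed maximizing geodesic segment $t\mapsto\exp_p(tv)$ of unit speed. The function $\tau_p$ is locally Lipschitz on $I^+(p)$. Almost every point of $I^+(p)$ is an interior point of a unique maximal ray, whose tangent is $X_p=-\nabla\tau_p$. In polar coordinates write $d\m_i=\cJ(v,t)\,dt\,dv$. By the Raychaudhuri equation, $h=\cJ^{1/(n-1)}$ satisfies $h''\le\frac K{n-1}h$. So along a ray of length $T\le C$,
\begin{equation}\label{eq:jac}
c\Big(\frac{T-t}{T-t'}\Big)^{n-1}\le\frac{\cJ(v,t)}{\cJ(v,t')}\le e^{C(t-t')}\Big(\frac t{t'}\Big)^{n-1},\qquad0<t'\le t<T .
\end{equation}
Moreover, the Jacobian of $\exp_p$ at $tv$ is at most $1+Ct^2$ (Bishop's inequality).

Almost every pair $x\ll y$ is joined by a unique maximizing geodesic $\gamma_{xy}:[0,1]\to M_i$. For fixed $x\in D_i$, \eqref{eq:jac} gives
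\begin{equation}\label{eq:mcp}
\big(y\mapsto\gamma_{xy}(t)\big)_\sharp\,\m_i|_{D_i\cap I^+(x)}\le t^{-n}e^{C(1-t)}\m_i .
\end{equation}
It also gives $\cJ(v,t)\le\frac Ct\int_{t/2}^t\cJ(v,t')\,dt'$. We record what follows from this by integration along rays.

Let $\Omega=I(p',q')\subset D_i$ and $p\in\Omega\cup\{p'\}$. Suppose that on $\Omega\cap\{\tau_p\ge\sigma\}$ a function $h$ is locally Lipschitz, nondecreasing along rays from $p$, and has oscillation at most $\omega$. Then
\begin{equation}\label{eq:flux}
\int_{\Omega\cap\{\tau_p\ge\sigma\}}dh(X_p)\,d\m_i\le C\,\frac\omega\sigma\,\m_i(\Omega).
\end{equation}
For $p\in D_i$, let $\cE(p,\delta)$ be the set of points $\alpha(t)$, where $t\ge\delta$ and $\alpha:[0,t+\delta]\to D_i$ is a ray from $p$. For $\delta\le\sigma$ we have
\begin{equation}\label{eq:ext}
\m_i\big(D_i\cap\{\tau_p\ge\sigma\}\setminus\cE(p,\delta)\big)+\m_i\big(D_i\cap\{\sigma\le\tau_p\le\sigma+\delta\}\big)\le C\delta/\sigma .
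\end{equation}

\subsection{Entropy}
Let $\lambda$ be a finite measure. For a probability measure $\pi=\rho\lambda$ we set $\Ent(\pi|\lambda)=\int\log\rho\,d\pi$. We set it equal to $\infty$ if $\pi$ has no density. For every set $Z$,
\begin{equation}\label{eq:ent}
\pi(Z)\log\frac1{\lambda(Z)}\le\Ent(\pi|\lambda)+C,
\end{equation}
where $C$ depends only on an upper bound for the mass of $\lambda$. For random points, $\Ent(x,y,\dots)$ is the entropy of the joint law relative to the product of the reference measures. The mutual information is $\mathcal I(x;y)=\Ent(x,y)-\Ent(x)-\Ent(y)$. It does not increase along a Markov chain.

\begin{lemma}\label{lem:ent}
Let $(X,\n)$ be a finite measure space and $\cR\subset X\times X$ measurable. Let $\cC$ be the set of probability measures on $\cR$ whose pair of marginals lies in a given convex set that is closed in total variation. Assume that these marginals are at most $\Lambda\n$, and that $\cS=\inf_\cC\Ent(\cdot|\n^{\otimes2})<\infty$. Then there is a unique minimizer $\pi=\rho\,\n^{\otimes2}$, and
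\begin{enumerate}
\item $\Ent(\pi'|\pi)\le\Ent(\pi'|\n^{\otimes2})-\cS$ for all $\pi'\in\cC$;
\item if $A\times B\subset\cR$, then $\int_A\esssup_{y\in B}\rho(x,y)\,d\n(x)\le\Lambda$. The same holds with the two factors exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
Existence, uniqueness and (1) hold for every convex, variation closed set of probability measures \cite[Theorems 2.1, 2.2]{Csi}. Replace $\pi|_{A\times B}$ by the product measure with the same marginals. The result lies in $\cC$, and its entropy is not larger. So $\rho(x,y)=a(x)b(y)$ on $A\times B$. The integral in (2) then equals $\esssup_{y\in B}\int_A\rho(x,y)\,d\n(x)\le\Lambda$.
\end{proof}

\section{Time functions with square integrable Hessian}\label{sec:time}

\begin{proposition}\label{prop:time}
Fix $p\in D$, a lift of $p$, and a small $\delta>0$. For all large $i$, every $\epsilon>0$ and every Riemannian norm $|\cdot|$ on $M_i$, there are a smooth function $u$ and a continuous function $f\ge0$ on $D_i$ with the following properties. Here $v$ is any future directed unit timelike vector.
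\begin{enumerate}
\item $du(v)\ge\frac12$, and $|u|\le C$ with $C$ independent of $p$ and $\delta$.
\item $\int f^2d\m_i\le C(\delta)$, and $|\nabla^2u|_v\le C(L)f$ whenever $du(v)\le L$.
\item $u(x)\ge\tau_p(x)-\epsilon$ if $\tau_p(x)\ge\delta/2$. Moreover, $u(x)\le\tau_p(x')-\tau(x,x')+\epsilon$ if $x'\in D_i^+$ and $\tau(x,x')\ge\delta/2$. In particular $|u-\tau_p|\le\epsilon$ on $\cE(p,\delta)$.
\item $\int_{\cE(p,\delta)}|du-d\tau_p|\,d\m_i\le\epsilon$.
\end{enumerate}
The constants do not depend on $i$, $\epsilon$ or the norm.
\end{proposition}

\begin{proof}
We fix $i$. The function $u$ will depend on a large parameter $\lambda$.

\smallskip\noindent{\bf (1)} \emph{The data.}
On $D_i'$ set
\[
h_0=\min\big\{\tau_p,\ \tau_{o_4^-}-R+R'(\tau_p-\delta/8)^+\big\},\qquad R=1+\sup\nolimits_{D_i'}\tau_{o_4^-},
\]
where $R'$ is so large that $h_0=\tau_p$ on $\{\tau_p\ge\delta/4\}$. Then $h_0$ is locally Lipschitz, $|h_0|\le R$, and $h_0(y)-h_0(x)\ge\tau(x,y)$ for $x\le y$.

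By \cite{BS}, $D_i'=\R\times S'$ with metric $-N^2dt^2+g_t$ and Cauchy slices. Choose $t_0$ with $|t|<t_0-1$ on $D_i^+$. Choose a compact smooth domain $S\subset S'$ such that $\R\times\operatorname{int}S$ contains all points with $|t|\le t_0$ that are causally related to $D_i^+$. We mollify $h_0$ with a partition of unity and multiply by a constant slightly larger than $1$. This gives a smooth function $h$ on $[-t_0,t_0]\times S$ with $|h-h_0|\le1/\lambda$ and $dh(v)\ge1$ for all $v$.

We work in $D_i'\times(\R/2z_0\mathbb Z)$ with the metric $g+dz^2$, where $z_0$ is a large multiple of $R$. Let $\zeta(z)$ be smooth and even, with $0<\zeta'\le1$ on $(0,z_0)$ and $\zeta=z-z_0/2$ on $[1,z_0-1]$. Set $\hat h=\sqrt2h-\zeta$ and $\hat h_0=\sqrt2h_0-\zeta$. If $\nu$ is a future unit timelike vector and $w=dz(\nu)$, then
\[
d\hat h(\nu)\ge\sqrt{2(1+w^2)}-|w|\ge1,\qquad\ric(\nu,\nu)\ge-K(1+w^2).
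\]
In the same way, $\hat h_0$ increases along a causal curve by at least its length.

Suppose that a future directed geodesic of length at least $\delta/8$ realizes the distance from a spacelike hypersurface, and that $\ric\ge-5K$ along it. By Riccati comparison, the mean curvature $H=\dv\nu$ at the foot point is at least $-C_1$, where $C_1=C_1(n,K,\delta)$. Let $\lambda_0=20K+1$. Choose a smooth odd function $\Xi$ with
\[
\Xi'\ge\lambda_0,\qquad\Xi(s)=\lambda s\ \text{ for }|s|\le\tfrac{C_1+4}\lambda,\qquad|\Xi(s)|\le C_1+5+\lambda_0|s| .
\]
We set $\cH=\Xi(\hat h)+\kappa(t)$. Here $\kappa$ is smooth and nondecreasing and vanishes for $|t|\le t_0-1$. We take $|\kappa(\pm t_0)|$ so large that $\cH$ is greater than the mean curvature of $\{t=t_0\}$ on that slice, and smaller than that of $\{t=-t_0\}$ on that slice.

\smallskip\noindent{\bf (2)} \emph{The hypersurface.}
We claim that there is a smooth spacelike graph $\Sigma=\{t=T(y,z)\}$ over $S\times S^1$, even in $z$, with
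\[
H=\cH,\qquad T=0\ \text{ on }\partial S\times S^1,\qquad|T|<t_0,\qquad|w|<2,
\]
where $w=dz(\nu)$ for the future unit normal $\nu$.

We use the continuity method for $\cH_s=(1-s)(H_0(y)+\lambda_1t)+s\cH$, where $H_0$ is the mean curvature of $\{t=0\}$. For large $\lambda_1$, all $\cH_s$ satisfy the inequalities at $t=\pm t_0$, and $d\cH_s(\nu)\ge\max\{\lambda_0,s\Xi'\}$. For $s=0$ a solution is $T=0$. Acting on the normal speed, the linearization of $H-\cH_s$ at a solution is $\Delta-\mathcal V$, where
\[
\mathcal V=|\II|^2+\ric(\nu,\nu)+d\cH_s(\nu)\ge\tfrac34\,d\cH_s(\nu)>0\quad\text{if }|w|\le2 .
\]
So the set of admissible $s$ is open. Since $\partial_z$ is a Killing field,
\begin{equation}\label{eq:jacobi}
-\Delta w+\mathcal Vw=-\partial_z\cH_s=s\,\Xi'(\hat h)\,\zeta',\qquad w|_{\partial\Sigma}=0 .
\end{equation}
By the maximum principle, $|w|\le2$ implies $|w|\le4/3$, and $\Sigma$ cannot touch $\{t=\pm t_0\}$.

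We now use Bartnik's gradient estimate \cite[Theorem 3.1]{Bar}. It applies to compact spacelike hypersurfaces in a fixed compact region whose boundary is empty or a fixed submanifold of $\{t=0\}$. It bounds $dt(\nu)$ in terms of these data and the $C^1$-norm of the prescribed mean curvature. Hence the equation is uniformly elliptic, and standard quasilinear estimates bound all derivatives of $T$. So the set of admissible $s$ is closed, and the claim follows. These last bounds depend on $i$ and $\lambda$, and are not used again.

Let $\Sigma^+=\Sigma\cap\{0\le z\le z_0\}$. By symmetry, $w=0$ on $\partial\Sigma^+$. By \eqref{eq:jacobi}, $w>0$ in the interior, that is, $\partial_zT>0$. So the interior of $\Sigma^+$ is a graph $z=z_0/2+\sqrt2\,u(x)$ over an open subset of $D_i'$. The function $u$ increases to the future, and
\begin{equation}\label{eq:graph}
|\nabla u|^2:=-g(\nabla u,\nabla u)=\tfrac12(1+w^{-2}),\quad d\vol=w\,dA,\quad\II=-\sqrt2\,w\,\nabla^2u .
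\end{equation}
The induced metric is $g+2du^2$. We set $f=|\II|$. If $du(v)\le L$, then $w^{-1}$ and $|du|_v$ are at most $\sqrt2L$. This gives the pointwise bound in (2), and $du(v)\ge|\nabla u|\ge\frac12$.

\smallskip\noindent{\bf (3)} \emph{Barriers.}
Let $x\in D_i$, and let $(x,z)$ lie on or above $\Sigma$. Let $\hat y\in D_i^+\times S^1$ lie in its future, at time separation $\varrho\ge\delta/8$. The distance from $\Sigma$ to $\hat y$ is at least $\varrho$. By the choice of $S$ it is attained at an interior point $\hat x$. The realizing geodesic is normal to $\Sigma$, so its $z$-velocity is at most $2$ in absolute value, and $\ric\ge-5K$ along it. Since $\kappa\le0$ at $\hat x$, we get $\Xi(\hat h(\hat x))\ge-C_1$. Hence
\[
\hat h_0(\hat y)\ge\varrho-(C_1+2)/\lambda .
\]
For $\hat y=(o_2^+,z)$ this gives $\zeta(z)\le\sqrt2R$. By time reversal, $\zeta(z)\ge-\sqrt2R$ if $(x,z)$ lies on or below $\Sigma$. So $u$ is defined on all of $D_i$, and $|u|\le R$.

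Now take $(x,z)\in\Sigma^+$ and $\hat y=(x',z+\tau(x,x')/\sqrt2)$. Then $\varrho=\tau(x,x')/\sqrt2$, and
\[
u(x)\le h_0(x')-\tau(x,x')+\tfrac{C_1+2}{\sqrt2\lambda}.
\]
Since $h_0\le\tau_p$, this is the upper bound in (3). For the lower bound we use the time-reversed inequality, with $x'$ at distance $\delta/4$ from $p$ on a ray to $x$. Both bounds together give $|\hat h|\le(C_1+4)/\lambda$, and so $\Xi'(\hat h)=\lambda$, on the part of $\Sigma^+$ over $\cE=\cE(p,\delta)$.

\smallskip\noindent{\bf (4)} \emph{The $L^2$-bound.}
The slices $\Sigma\cap\{z=0\}$ and $\Sigma\cap\{z=z_0\}$ are spacelike graphs over $S$. Extended by zero, they can be crossed by future timelike curves only upwards. So each ray from $o_4^-$ meets such a slice at most once. The area element of the slice at $\exp(tv)$ is at most $V_i\cJ(v,t)\,dv$, and $t\ge c$. By \eqref{eq:jac}, both slices have area at most $CV_i$. Also $\int_{\Sigma^+}w\,dA\le CV_i$ by \eqref{eq:graph}.

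The tangent field $Z=\partial_z+w\nu$ has divergence $wH$ on $\Sigma$. It is tangent to $\partial\Sigma$, and it is a unit conormal along the two slices. Since $Zt\ge0$, the divergence theorem, with smooth approximations of $\operatorname{sgn}t$, gives $\int_{\Sigma^+}wH\operatorname{sgn}t\le CV_i$. As $|\Xi(\hat h)|\le C$, we get $\int_{\Sigma^+}w|\kappa|\le CV_i$, and hence $\int_{\Sigma^+}w|H|\le CV_i$.

For $s=1$, equation \eqref{eq:jacobi} reads
\[
-\Delta w+\big(|\II|^2+\ric(\nu,\nu)\big)w+Z\big(\Xi(\hat h)\big)+Z\kappa=0 .
\]
We have $Z\kappa\ge0$ and $\int_{\Sigma^+}\Delta w\le0$. One more integration by parts yields
\[
\int_{\Sigma^+}|\II|^2w\le5K\int_{\Sigma^+}w+\int_{\Sigma^+}\Xi(\hat h)\,wH+CV_i\le CV_i .
\]
This proves (2), uniformly in $\lambda$.

\smallskip\noindent{\bf (5)} \emph{The gradient.}
We integrate \eqref{eq:jacobi} over $\{w>1\}$ and obtain $\int\Xi'(\hat h)(w-1)^+dA\le CV_i$. Since $(1-|\nabla u|)^+\le(w-1)^+$, it follows that $\int_\cE(1-|\nabla u|)^+d\m_i\to0$ as $\lambda\to\infty$.

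Each ray meets $\cE$ in an interval, and $u\to\tau_p$ uniformly on $\cE$. Integration by parts along rays gives $\int_\cE(du(X_p)-1)\,d\m_i\to0$. Because $du(X_p)\ge|\nabla u|$, both functions tend to $1$ in $L^1(\cE)$. The component of $\nabla u$ orthogonal to $X_p$ has length $(du(X_p)^2-|\nabla u|^2)^{1/2}$, so it tends to $0$ in $L^1(\cE)$. This proves (4).
\end{proof}

\subsection{A countable family of time functions}
Fix a countable dense set of \emph{vertices} in $D$, together with lifts. Any prescribed point and lift may be included.

Let $p$ be a vertex. By (Y) and compactness, the following holds for all small $\delta$. Every $x\in D_i$ with $\tau(o_1^-,x)\le\frac12\tau(o_1^-,p)$ admits a point $x'\in D_i^+$ with $\tau(x,x')\ge\delta$ and $\tau(o_1^-,x')<\tau(o_1^-,p)$. Then $\tau_p(x')=0$, and so $u(x)<0$ by (3). Hence
\begin{equation}\label{eq:proper}
\{u\ge0\}\cap J^-(y)\ \text{ is a compact subset of }D_i\text{ for every }y\in D_i .
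\end{equation}

We enumerate as $(p_b,\delta_b)_{b\in\N}$ the pairs of a vertex and such a small rational $\delta$. We set $\cE_b=\cE(p_b,\delta_b)$. For $b\le b_i$, where $b_i\to\infty$ slowly, let $u_b,f_b$ be given by Proposition \ref{prop:time} with $\epsilon=1/i$. We choose the norm on covectors to dominate $|\cdot|_v$ for all unit tangents $v$ of maximizing geodesics in $D_i^+$ of length at least $1/i$. These vectors form a compact set. We define
\[
\bar u=\sum_b2^{-b}u_b,\quad f^2=\sum_b\frac{2^{-b}f_b^2}{C(\delta_b)},\quad\mu_i=(1+f^2)\,\m_i|_{D_i},\quad G_{ab}=g(\nabla u_a,\nabla u_b).
\]
Then $\mu_i(D_i)\le C$. We have $|G_{ab}|\le2\,du_a(X_{o_1^-})\,du_b(X_{o_1^-})$. So, by \eqref{eq:flux}, each $G_{ab}$ is bounded in measure over compact subsets of $D$, uniformly in $i$.

For a timelike geodesic $\gamma$ we write $\dot\gamma$ for the unit tangent, and $F=\int_\gamma f$ for the integral with respect to proper time. For $\gamma=\gamma_{xy}$ we write $F(x,y)$.

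\begin{lemma}\label{lem:straight}
Assume that $du_a(\dot\gamma)\le L$ at some point of $\gamma$, and that $F\le c(a,L)$. Then $du_a(\dot\gamma)$ oscillates by at most $CF$ along $\gamma$. If the assumptions hold for both $a$ and $b$, then so does $G_{ab}$.
\end{lemma}

\begin{proof}
As long as $du_a(\dot\gamma)\le2L$, we have $|\nabla^2u_a|_{\dot\gamma}\le Cf$ and $|du_a|_{\dot\gamma}\le3L$. Integrate along $\gamma$.
\end{proof}

\begin{lemma}\label{lem:close}
Let $x_i\ll y_i$ in $D_i$ and $y_i\to y\in D$, along some subsequence. Each of the following conditions implies $x_i\to y$.
\begin{enumerate}
\item $\bar u(y_i)-\bar u(x_i)\to0$.
\item $\tau(x_i,y_i)\to0$ and $F(x_i,y_i)\to0$, every sequence $G_{ab}(y_i)$ is bounded, and $u_a(y_i)-u_a(x_i)\le C\tau(x_i,y_i)$ for one $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (1). Let $x$ be a limit point of $\phi_i(x_i)$, let $p\ll y$ be a vertex, and let $x'\gg x$ be close to $x$. Apply Proposition \ref{prop:time}(3) with $p_b=p$ and $\delta_b$ small. It gives $\tau_p(y)\le\tau_p(x')$. Letting $x'\to x$, we get $p\ll x$. Also $x\ll q$ for every $q\gg y$. So $x=y$ by (Y).

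Assume (2). By Lemma \ref{lem:straight}, $du_a(\dot\gamma)$ is bounded at $y_i$. Hence so is $du_b(\dot\gamma)\le8|G_{ab}|\,du_a(\dot\gamma)$, for every $b$. The same lemma gives $u_b(y_i)-u_b(x_i)\to0$, and (1) follows.
\end{proof}

\section{Segment inequalities}\label{sec:seg}

\begin{definition}
A Borel function $\rho\ge0$ on the chronological pairs of $D_i$ is \emph{$\Lambda$-balanced} if for all $z\in D_i$
\[
\int_{x\ll z}\esssup_{y\gg z}\rho(x,y)\,d\m_i(x)\le\Lambda,\qquad\int_{y\gg z}\esssup_{x\ll z}\rho(x,y)\,d\m_i(y)\le\Lambda .
\]
\end{definition}

Let $B_a(x,y)$ be the sum of the values of $du_a(\dot\gamma_{xy})$ at the two endpoints.

\begin{lemma}\label{lem:seg}
Let $\rho$ be $\Lambda$-balanced. Assume that $\rho(x,y)>0$ implies $I(x,y)\subset\Omega$, $\tau(x,y)\ge r/L$ and $u_a(y)-u_a(x)\le Lr$. Then
\[
\iint\big(F^2+B_a\min\{1,F^2\}\big)\,\rho\,d\m_i\,d\m_i\le C(a,L)\,\Lambda\,r^2\int_\Omega f^2d\m_i .
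\]
\end{lemma}

\begin{proof}
Put $\rho^*(x,z)=1_\Omega(z)\esssup_{y\gg z}\rho(x,y)$. The topology has a countable base. So for a.e.\ pair we have $\rho(x,y)\le\rho^*(x,z)$ for all $z\in I(x,y)$. For $\frac12\le t<1$, \eqref{eq:mcp} gives
\[
\iint f^2(\gamma_{xy}(t))\,\rho\le C\iint_{x\ll z}f^2(z)\,\rho^*(x,z)\le C\Lambda\int_\Omega f^2 .
\]
For $t\le\frac12$ we reverse time. Since $\tau(x,y)\le2Lr$, the Cauchy--Schwarz inequality gives the bound for $F^2$.

It remains to integrate the endpoint values of $du_a(\dot\gamma)$ over the pairs where they exceed $4L^2$. By symmetry we treat the upper endpoint. Fix $x$ and a ray $\alpha$ from $x$, and put $\dot u=du_a(\dot\alpha)$. Call $t$ bad if $\rho(x,\alpha(t))>0$ and $\dot u(t)>4L^2$.

For bad $t$ there is a time in $[t/2,t]$ at which $\dot u\le2L^2$. So $\int_{t/2}^tf\ge c$ by Lemma \ref{lem:straight}, and hence $1\le Cr\int_{t/2}^tf^2$. Together with \eqref{eq:jac} this gives, almost everywhere,
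\[
\rho(x,\alpha(t))\,\cJ(t)\le Cr\int f^2(\alpha(t'))\,\rho^*(x,\alpha(t'))\,\cJ(t')\,dt' .
\]
The right side does not depend on $t$, and the integral of $\dot u$ over the bad times is at most $Lr$. We multiply by $\dot u(t)$ and integrate over bad $t$, over rays, and over $x$. The result is at most $Cr^2\iint_{x\ll z}f^2(z)\rho^*(x,z)\le C\Lambda r^2\int_\Omega f^2$.
\end{proof}

\section{Construction of charts}\label{sec:charts}

\begin{proposition}\label{prop:chart}
Assume $V_i\to V\in[0,\infty]$. Let $p\in D$, and let $E\subset D\cap I^+(p)$ be compact with $\m(E)>0$. Then $E$ contains a $k$-chart, $k\le n$, whose coordinates are time separations from points, with $\Psi_1=\tau_p$. If $k<n$, then $V=0$. If $k=n$, then $V=1/\theta$ on the chart.
\end{proposition}

The proof fills this section. We make $p$ a vertex, and we pass to subsequences freely.

\subsection{Horizontal sequences}
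Given indices $a_1,\dots,a_k$, we put $\Phi=(u_{a_1},\dots,u_{a_k})$ and $G=(G_{a_ja_l})_{j,l}$. Where $G$ is invertible, the gradients span a timelike subspace. We then write $v^\perp$ for the component of $v$ orthogonal to this subspace, so that
\begin{equation}\label{eq:perp}
|v^\perp|^2=g(v,v)-G^{-1}(d\Phi(v),d\Phi(v)).
\end{equation}
We call a sequence of Borel sets $W_i\subset E_i$ \emph{horizontal}, with coordinates $\Phi$, if $p_{a_1}=p$ and all sequences $y_i\in W_i$ have the following properties:
\begin{itemize}
\item $y_i\in\cE_{a_1}\cap\dots\cap\cE_{a_k}$ for large $i$;
\item every $G_{ab}(y_i)$ is bounded, and $\liminf|\det G(y_i)|>0$;
\item $1_{\cE_b}(y_i)\,|(\nabla u_b)^\perp(y_i)|\to0$ for every $b$.
\end{itemize}

\begin{lemma}\label{lem:hor}
\begin{enumerate}
\item Along a subsequence, for every $\eta>0$, finitely many horizontal sequences cover $E_i$ up to a set of measure $\eta$.
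\item Let $W_i$ be horizontal and $\sigma,L>0$. Let $v$ denote the unit tangent of $\gamma_{xy}$ at $y$. Then the $\m_i^{\otimes2}$-measure of the set of $(x,y)\in D_i\times W_i$ with $\tau(x,y)\ge\sigma$, $\|d\Phi(v)\|\le L$ and $|v^\perp|\ge\sigma$ tends to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Push $\m_i|_{E_i}$ forward to $\R^{\N\times\N}\times\{0,1\}^\N$ by the map $((G_{ab}),(1_{\cE_b}))$. These measures are tight, so we may assume that they converge. Call $b$ active at a point of the target if its indicator there is $1$.

By \eqref{eq:ext}, almost every point for the limit measure has an active index $a_1$ with $p_{a_1}=p$. Extend it to a maximal tuple of active indices with $\det G\ne0$. Its length is at most $n$. By maximality, the expression \eqref{eq:perp} for $v=\nabla u_b$ vanishes for all active $b$. Finitely many compact sets, on each of which one tuple works, carry all but $\eta/2$ of the limit measure. We take preimages of slowly shrinking neighborhoods of these sets.

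(2) Let $\epsilon<\sigma$. By (Y), the points $x$ in question accumulate only on $\overline D$. So each of them has a vertex $p'$, from a finite set depending on $\epsilon$, with $|\tau_{p'}-\tau_x|\le\epsilon$ on $D_i$. We apply \eqref{eq:flux} to $\tau_{p'}-\tau_x$ and the rays from $x$:
\[
\int_{D_i\cap\{\tau_x\ge\sigma\}}\big(-g(X_{p'},X_x)-1\big)\,d\m_i\le C\epsilon/\sigma .
\]
The integrand is $\cosh\beta-1$, where $\beta$ is the hyperbolic angle between the two fields. Choose $b$ with $p_b=p'$ and $\delta_b\le\epsilon$, and use \eqref{eq:ext} and Proposition \ref{prop:time}(4). Outside a set of $y$ of small measure, $y\in\cE_b$ and $|v+\nabla u_b|_v$ is small. Both errors tend to $0$ as $i\to\infty$ and then $\epsilon\to0$, uniformly in $x$. The claim follows from \eqref{eq:perp} and the definition of horizontality.
\end{proof}

\subsection{Diamonds with many chronological pairs}
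The next lemma replaces the doubling property.

\begin{lemma}\label{lem:diamond}
There are a horizontal sequence $W_i$, constants $c,L$, and arbitrarily small $r>0$ with the following property. For infinitely many $i$ there is a diamond $\Omega=I(p',q')$ with $p',q'\in D_i$, $\|\Phi(q')-\Phi(p')\|\le Lr$ and
\[
\m_i^{\otimes2}\big\{(x,y):\ y\in W_i,\ \ \tau(p',x),\,\tau(x,y),\,\tau(y,q')\ge r\big\}\ge c\,\mu_i(\Omega)^2 .
\]
\end{lemma}

\begin{proof}
{\bf (1)} Let $o=o_1^-$ and $4a=\min_E\tau_o$. For small dyadic $s$, let $\cC_s$ be the set of laws of random pairs $p'\ll q'$ in $D_i$ such that
\begin{itemize}
\item $q'$ is uniformly distributed on $E_i$,
\item the law of $p'$ is at most $e^{C_0s}\m_i(E_i)^{-1}\m_i|_{\{\tau_o\ge3a-s\}}$,
\item $\EE[\bar u(q')-\bar u(p')]\le C_0s$.
\end{itemize}
These are conditions on the marginals, so Lemma \ref{lem:ent} applies. Let $\cS_i(s)$ be the minimal entropy and $\pi_s$ the minimizer. We choose $C_0$ so large that the following two facts hold.

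First, take a nonempty open set $O\Subset D$ near $o$ with $\tau\ge\frac72a$ on $O\times E$. Draw $x\in\phi_i^{-1}(O)$ and $q'\in E_i$ independently and uniformly, and put $p'=\gamma_{xq'}(1-s)$. By \eqref{eq:mcp} and \eqref{eq:flux}, the law of $(p',q')$ lies in $\cC_s$. By the time reverse of \eqref{eq:mcp}, its density is at most $Cs^{-n}$. Hence $-C\le\cS_i(s)\le n\log\frac1s+C$.

Second, move $p'$ by the distance $s$ towards $o$ along its ray. By \eqref{eq:jac} and \eqref{eq:flux}, this maps $\cC_s$ into $\cC_{2s}$ and raises the entropy by at most $C_0s$.

We may assume that $\cS_i(s)$ converges for all $s$. By the first fact, there are arbitrarily small $s$ with $\cS_i(s)\le\cS_i(2s)+n$ for large $i$. Fix such an $s$, and write $\cS=\cS_i(2s)$ and $\pi_{2s}=\rho\,\m_i^{\otimes2}$. The second fact gives $\pi^1\in\cC_{2s}$ with entropy at most $\cS+C$, concentrated on $\{\tau\ge s\}$. The constants below do not depend on $s$.

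\smallskip\noindent{\bf (2)} Let $\gamma$ be the geodesic joining a pair with law $\pi^1$. Let $(p',x,y,q')$ be the Markov chain whose three consecutive pairs have the laws of $(\gamma(\frac j3),\gamma(\frac{j+1}3))$, $j=0,1,2$. Consecutive points have time separation at least $r:=s/3$. By \eqref{eq:mcp}, each consecutive pair has entropy at most $\cS+C$. The law $\pi'$ of $(p',q')$ has the same marginals as $\pi^1$, so $\pi'\in\cC_{2s}$. Therefore
\[
\cS\le\Ent(p',q')\le\mathcal I(x;y)+C\le\cS-\Ent(x)-\Ent(y)+C .
\]
Entropies of single points are bounded from below. It follows that $\Ent(y)\le C$, and that $\Ent(\pi'|\pi_{2s})\le C$ by Lemma \ref{lem:ent}(1). The Markov property gives
\begin{equation}\label{eq:cond}
\Ent(p',x,y,q')-\Ent(p',q')\le2\cS+C .
\end{equation}

We apply Lemma \ref{lem:ent}(2) to the rectangles $I^-(z)\times I^+(z)$ and get
\[
\int\rho\,\mu_i(I(p',q'))\,d\pi_{2s}=\int\Big(\iint_{p'\ll z\ll q'}\rho^2\Big)d\mu_i(z)\le C .
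\]
By Jensen's inequality, $\EE\log\big(\rho(p',q')\,\mu_i(I(p',q'))\big)\le\Ent(\pi'|\pi_{2s})+C\le C$. By Lemma \ref{lem:ent}(1), $\EE\log\rho(p',q')\ge\cS$. Hence $\EE\log\mu_i(I(p',q'))\le C-\cS$.

Let $\mathcal K(p',q')$ be the entropy of the conditional law of $(x,y)$ relative to $\mu_i(\Omega)^{-2}(\m_i|_\Omega)^{\otimes2}$, where $\Omega=I(p',q')$. This reference measure has mass at most one, so $\mathcal K\ge0$. The last estimate and \eqref{eq:cond} give $\EE\,\mathcal K\le C$.

\smallskip\noindent{\bf (3)} We have $\EE[\bar u(q')-\bar u(y)]\le Cr$. By Lemma \ref{lem:close}, for small $r$ the point $\phi_i(y)$ lies with high probability in any given neighborhood of $E$. Since $\Ent(y)\le C$, sets of small $\m_i$-measure have small probability by \eqref{eq:ent}. So Lemma \ref{lem:hor}(1) gives finitely many horizontal sequences, independent of $r$, whose union contains $y$ with probability at least $\frac12$.

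One of them, $W_i$, contains $y$ with probability at least $c$, for infinitely many $r$ and, for each of these, infinitely many $i$. By Markov's inequality there is a value of $(p',q')$ for which this conditional probability is at least $c/2$, while $\mathcal K\le C$ and $\bar u(q')-\bar u(p')\le Cr$. Now apply \eqref{eq:ent}.
\end{proof}

\subsection{Densities}
We fix this horizontal sequence and a large number $L$. Constants may depend on $L$. From now on $s$ is a dyadic number below a threshold that depends on $L$.

For $y\in W_i$ let $Q_y=-G(y)^{-1}$, time-oriented by $\xi_1>0$, and put $|\cdot|_y=|\cdot|_{Q_y}$. For $x\in D_i$ put $\xi=\Phi(y)-\Phi(x)$. We define
\begin{align*}
A_s(y)&=\{\xi\in\R^k:\ s/2<\|\xi\|\le s,\ \ \|\xi\|<L|\xi|_y\},\\
P_s(y)&=\{x\in D_i:\ \|\xi\|\le s\le6L\,\tau(x,y)\}.
\end{align*}
A point $x\in P_s(y)$ is \emph{regular} if $F(x,y)\le s^{1/4}$ and $|v^\perp|\le s^{1/4}$, where $v$ is the unit tangent of $\gamma_{xy}$ at $y$. By Lemma \ref{lem:straight} and \eqref{eq:perp}, a regular point satisfies
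\begin{equation}\label{eq:reg}
s\,\|G(x)-G(y)\|+\|\xi-\tau(x,y)\,d\Phi(v)\|+\big||\xi|_y-\tau(x,y)\big|\le Cs^{5/4}.
\end{equation}
Let $B=\sum_jB_{a_j}\ge1$. For a diamond $\Omega\subset D_i$ and $\Theta>0$ we set
\begin{align*}
e_s(y,\Omega)&=\int_{\Omega\cap P_s(y)}\big(sf(x)+B(x,y)1_{\{x\text{ not regular}\}}\big)\,d\m_i(x),\\
W_i(\Omega,\Theta)&=\big\{y\in W_i\cap\Omega:\ \m_i(\Omega\cap\{\|\xi\|\le t\})\le\Theta t^k\text{ for all }t>0\big\}.
\end{align*}
Where $G$ is invertible, let $\partial_j=\sum_l(G^{-1})_{jl}\nabla u_{a_l}$. Then $d\Phi(\partial_j)$ is the $j$-th unit vector. Let $\psi$ be smooth with compact support in the invertible matrices. Proposition \ref{prop:time}(2), with $v$ parallel to $\nabla u_{a_1}$, gives
\begin{equation}\label{eq:div}
|\dv(\psi(G)\partial_j)|\le Cf .
\end{equation}

\begin{lemma}\label{lem:err}
Let $\Omega=I(p',q')\subset D_i$.
\begin{enumerate}
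\item Assume that $\Phi$ has oscillation at most $Lr$ on $\Omega$, where $r\le1$. Let $W'=W_i\cap\{\tau(p',\cdot)\ge r,\ \tau(\cdot,q')\ge r\}$. Then for Borel sets $Z\subset\R^k$,
\[
\m_i(W'\cap\Phi^{-1}(Z))\le C\mu_i(\Omega)\,r^{-1}\mathcal L^k(Z)^{1/k}.
\]
In particular, for $\Theta=N\mu_i(\Omega)r^{-k}$ the set $W'\setminus W_i(\Omega,\Theta)$ has measure at most $CN^{-1/k}\mu_i(\Omega)$.
\item $\int_{W_i(\Omega,\Theta)}e_s(y,\Omega)\,d\m_i(y)\le C\Theta s^{k+1}\mu_i(\Omega)+o(1)$ as $i\to\infty$, for fixed $s$ and uniformly in $\Omega$ and $\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varphi$ be the product of $\psi(G)$ with cutoff functions of $\tau(p',\cdot)/r$ and $\tau(\cdot,q')/r$ that vanish on $[0,\frac12]$. We choose them so that $\varphi\ge0$, and $\varphi=1$ on $W'$. On the support of $\varphi$ we have $|d\tau_{p'}(\partial_j)|\le C\sum_ldu_{a_l}(X_{p'})$, and similarly for $q'$. By \eqref{eq:flux} and \eqref{eq:div},
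\[
\int|\dv(\varphi\,\partial_j)|\,d\m_i\le C\mu_i(\Omega)/r .
\]
So $\Phi_\sharp(\varphi\,\m_i)$ has a density whose gradient has total variation at most $C\mu_i(\Omega)/r$. The first claim follows from the Sobolev inequality for BV functions and H\"older's inequality. The second claim then follows from the Hardy--Littlewood maximal inequality for $\Phi_\sharp(\m_i|_\Omega)$.

(2) Let $\rho$ be the indicator of the pairs with $y\in W_i(\Omega,\Theta)$ and $x\in\Omega\cap P_s(y)$. Suppose that $\rho(x,y)=1$ and $x\ll z\ll y$. The coordinates are monotone, so $\Phi(x)$ and $\Phi(y)$ lie within $s$ of $\Phi(z)$. Hence $\rho$ is $\Theta(2s)^k$-balanced. For the same reason $\int\rho(x,y)\,d\m_i(y)\le\Theta(2s)^k$, which bounds the term $sf(x)$.

By Lemma \ref{lem:seg}, the pairs with $F>s^{1/4}$ contribute at most $C\Theta s^{k+3/2}\mu_i(\Omega)$. On the remaining non-regular pairs $B\le C$ by Lemma \ref{lem:straight}. Their measure tends to $0$ by Lemma \ref{lem:hor}(2).
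\end{proof}

Let $\chi:[0,\infty]\to[0,1]$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty]$. Let $\psi_0$ be a cutoff function that equals $1$ near the zero matrix and has small support. On the set where $\xi\in\bigcup_sA_s(y)$ we define
\[
\chi_y(x)=\psi_0(G(x)-G(y))\;\chi\big(|\xi|_y/\tau(x,y)\big).
\]
Since $\Phi$ is a submersion on the support of $\chi_y$, the measure $\xi_\sharp(\chi_y\m_i)$ has a Lebesgue density $\vartheta_y$. By \eqref{eq:reg}, $\chi_y=1$ at regular points with $\xi\in A_s(y)$.

\begin{lemma}\label{lem:dens}
\begin{enumerate}
\item $\int_{A_s(y)}|\nabla\vartheta_y|\le Cs^{-1}e_s(y,D_i)$.
\item Let $y\in\Omega=I(p',q')$, and put $N_y(s)=s^{-k}\int_{\Omega\cap\{\xi\in A_s(y)\}}\chi_y\,d\m_i$. Then
\[
N_y(s/2)\ge N_y(s)-Cs^{-k}\big(e_s(y,\Omega)+e_{s/2}(y,\Omega)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\chi_y$ is locally Lipschitz. On $\{\xi\in A_s(y)\}$ it vanishes outside $P_s(y)$, and $P_s(y)$ is compact in $D_i$ by \eqref{eq:proper}. So we may integrate by parts. The $\partial_j$-derivative of the second factor of $\chi_y$ is bounded by $CB/s$. It vanishes at regular points by \eqref{eq:reg}. Together with \eqref{eq:div} we get, on $\{\xi\in A_s(y)\}$,
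\[
|\dv(\chi_y\partial_j)|\le C\big(f+s^{-1}B\,1_{\{x\text{ not regular}\}}\big)1_{P_s(y)} .
\]
This proves (1).

If the support of $\psi_0$ is small enough, the field $\sum_j\xi_j\partial_j$ is future timelike on the support of $\chi_y$. So the indicator of $I^+(p')$ is nondecreasing along it. Let $\vartheta$ be the density of $\xi_\sharp(1_{I^+(p')}\chi_y\m_i)$. For test functions $\varphi\ge0$ we have $\int_{I^+(p')}\dv(\varphi(\xi)\chi_y\sum_j\xi_j\partial_j)\,d\m_i\le0$. Since $\partial_j\xi_l=-\delta_{jl}$, it follows that
\[
\xi\cdot\nabla\vartheta\le\xi_\sharp\Big(1_\Omega\sum\nolimits_j|\xi_j|\,|\dv(\chi_y\partial_j)|\,\m_i\Big)
\]
in the sense of distributions. Radial integration gives (2).
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Proposition \ref{prop:chart}]
{\bf (1)} \emph{A lower bound at all scales.}
Take $r$ and $\Omega$ from Lemma \ref{lem:diamond}. We first use a value $L_0$ of $L$ that is at least three times the constant of that lemma. Put $\Theta=N\mu_i(\Omega)r^{-k}$. By Lemma \ref{lem:err}(1), we can choose $N$ independently of $r$ so that the pairs in Lemma \ref{lem:diamond} with $y\in W_i(\Omega,\Theta)$ still have measure at least $c\mu_i(\Omega)^2$.

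Each such pair has $s/2<\|\xi\|\le s$ and $x\in P_s(y)$ for one of boundedly many $s\in[r/2,Cr]$. If $x$ is regular, then $\xi\in A_s(y)$ and $\chi_y(x)=1$. If $s_i\to0$ slowly, Lemma \ref{lem:err}(2) gives
\[
\sum_{s_i\le s\le Cr}s^{-k}\int_{W_i(\Omega,\Theta)}e_s(y,\Omega)\,d\m_i(y)\le CNr\cdot\frac{\mu_i(\Omega)^2}{r^k}+o(1).
\]
We now fix $r$ so small that $CNr$ is much smaller than $c$. For this $r$, $\mu_i(\Omega)$ is bounded away from $0$, because $\m$ has full support. So the term $o(1)$ is negligible, and Lemma \ref{lem:dens}(2) yields
\[
\int_{W_i(\Omega,\Theta)}\ \min_{s_i\le s\le r/2}N_y(s)\,d\m_i(y)\ge c\,\frac{\mu_i(\Omega)^2}{r^k}.
\]
From now on constants may depend on $r$. Since $N_y\le\Theta$, there are sets $W_i^*\subset W_i$ with $\m_i(W_i^*)\ge c$ such that
\begin{equation}\label{eq:lower}
\m_i\big(P_s(y)\cap\{\xi\in A_s(y)\}\big)\ge cs^k\qquad\text{for }y\in W_i^*,\ s_i\le s\le r/2 .
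\end{equation}
This remains true for all $L\ge L_0$.

Next we apply Lemma \ref{lem:err} to $\Omega=D_i$, with a large $\Theta$ and all integers $L\ge L_0$. We use Markov's inequality and remove at most half of $W_i^*$. We may then assume, for each $L$ and all small $s$, that
\begin{equation}\label{eq:small}
\limsup_{i\to\infty}\ \sup_{y\in W_i^*}e_s(y,D_i)\le C(L)\,s^{k+1/2}.
\end{equation}

\smallskip\noindent{\bf (2)} \emph{The coordinates are finite-to-one.}
Let $E^*\subset E$ be the support of a limit of $\m_i|_{W_i^*}$. Every $y\in E^*$ has a lift $y_i\in W_i^*$. Let $\Psi=(\tau_{p_{a_1}},\dots,\tau_{p_{a_k}})$ on $Y$. We apply Proposition \ref{prop:time}(3), with $x'$ on the extension of the ray through $y_i$. It shows that $\Phi(x_i)\to\Psi(y)$ for every lift $x_i$ of $y\in E^*$. By Lemma \ref{lem:err}(1), $\mathcal L^k(\Psi(E^*))>0$.

Let $\tilde\m$ be a limit of $(\phi_i,\Phi)_\sharp(\m_i|_{D_i})$ on $Y\times\R^k$. Over $E^*$ it is carried by the graph of $\Psi$. By Lebesgue differentiation, for a.e.\ $z$ the measures $\tilde\m(\,\cdot\times B_s(z))/\mathcal L^k(B_s)$ converge weakly to a finite measure $\m_z$ on $Y$. Outside a Lebesgue null set of $z$, these measures disintegrate $\tilde\m$ with respect to $\mathcal L^k$.

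Let $z$ be such a point and $y\in E^*\cap\Psi^{-1}(z)$. By Lemma \ref{lem:close}(2), the regular points of $P_s(y_i)$ lie over any given neighborhood of $y$, for small $s$ and large $i$. So \eqref{eq:lower} and \eqref{eq:small} give $\m_z(\{y\})\ge c$. Hence $E^*\cap\Psi^{-1}(z)$ is finite.

It follows that there are a closed ball $O\subset Y$ and a compact set $Z\subset\R^k$ of positive measure such that $\Psi$ maps $E_0=E^*\cap O\cap\Psi^{-1}(Z)$ bijectively onto $Z$. After shrinking $Z$, we have $\Psi_\sharp(\m|_{E_0})=\vartheta\,\mathcal L^k|_Z$, where $\vartheta(z)=\m_z(E_0)\ge c$ is continuous. We identify $E_0$ with $Z$. At a density point $z$ of $Z$,
\begin{equation}\label{eq:sheet}
\inf_{O'}\ \limsup_{s\to0}\ s^{-k}\,\tilde\m\big((O'\setminus E_0)\times B_s(z)\big)=0,
\end{equation}
where $O'$ runs through the neighborhoods in $Y$ of the corresponding point $y$.

\smallskip\noindent{\bf (3)} \emph{The approximate expansion of $\tau$.}
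Fix such a $z$, the corresponding $y$, and $L$. Along a subsequence, $Q_{y_i}\to Q$. The sets $A_1(y_i)$ are intersections of a convex cone with an annulus, and they satisfy a uniform Poincar\'e inequality. By Lemma \ref{lem:dens}(1) and \eqref{eq:small}, there are numbers $c_{i,s}$ with
\begin{equation}\label{eq:const}
\int_{A_s(y_i)}|\vartheta_{y_i}-c_{i,s}|\le Cs^{k+1/2}.
\end{equation}
By \eqref{eq:lower} they are bounded away from $0$. We may assume $c_{i,s}\to c_s$.

The factor $\psi_0$ differs from $1$ only at non-regular points, which have measure $O(s^{k+1/2})$. The regular points lie over $O'$. We let $i\to\infty$ in \eqref{eq:const} and use \eqref{eq:sheet}. With $A_s$ defined by $Q$, we obtain
\[
\int_{A_s\cap(z-Z)}\Big|\vartheta(z)\,\chi\Big(\frac{|\xi|_Q}{\tau(z-\xi,z)}\Big)-c_s\Big|\,d\xi=o(s^k).
\]
By \eqref{eq:reg} and \eqref{eq:small}, all $\xi\in B_s$ outside a set of measure $o(s^k)$ satisfy either $\tau(z-\xi,z)\le s/(6L)$ or $\tau(z-\xi,z)=|\xi|_Q+O(s^{5/4})$. On $A_s$, the factor $\chi$ equals $0$ in the first case and $1$ in the second. Since $c_s$ is bounded away from $0$, the first case has measure $o(s^k)$ in $A_s$. Hence
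\begin{equation}\label{eq:cs}
c_s\to\vartheta(z)\quad\text{as }s\to0 .
\end{equation}
On the rest of the annulus $\{s/2<\|\xi\|\le s\}$ we have $|\xi|_Q\le s/L$. As $L$ was arbitrary,
\begin{equation}\label{eq:aplim}
\operatorname*{ap\,lim}_{\xi\to0}\ \frac{\tau(z-\xi,z)-|\xi|_Q}{\|\xi\|}=0 .
\end{equation}
In particular, $Q=Q_z$ is determined by $\tau$ and is measurable in $z$.

\smallskip\noindent{\bf (4)} \emph{The volume.}
Here $o(1)$ refers to $i\to\infty$ followed by $s\to0$. Let $X$ be the set of regular $x\in P_s(y_i)$ with $\xi\in A_s(y_i)$. By \eqref{eq:small}, \eqref{eq:const} and \eqref{eq:cs}, the density of $\xi_\sharp(\m_i|_X)$ differs from $\vartheta(z)$ by $o(1)$ in mean over $A_s(y_i)$. So $\vol(X)=V_i(\vartheta(z)+o(1))\mathcal L^k(A_s)$.

Every $x\in X$ equals $\exp_{y_i}(-\tau(x,y_i)v)$, where $v$ satisfies \eqref{eq:reg} and $|v^\perp|\le1$. These tangent vectors fill a set of volume at most $Cs^n$. Bishop's inequality gives $Vs^k\le Cs^n$. So $V=0$ if $k<n$.

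Let $k=n$. By \eqref{eq:reg}, the same tangent vectors fill a set of volume at most $(1+o(1))|\det Q|^{1/2}\mathcal L^n(A_s)$. Hence $V\vartheta(z)\le|\det Q|^{1/2}$. On the other hand, by the area formula, the density of $\xi_\sharp(\m_i|_X)$ is $V_i^{-1}\sum_x|\det G(x)|^{-1/2}$, summed over the preimages in $X$. At some $\xi$ this density is positive and at most $\vartheta(z)+o(1)$. There the sum has at least one term. By \eqref{eq:reg} we get $|\det Q|^{1/2}\le V\vartheta(z)$. So $V=1/\theta(z)$, where we define $\theta=\vartheta\,|\det Q|^{-1/2}$ for every $k$.

\smallskip\noindent{\bf (5)} \emph{Uniform expansions.}
By the theorems of Lusin and Egorov, there is a compact set $Z_1\subset Z$ of positive measure on which $Q$ is continuous, and on which \eqref{eq:aplim} and the density of $Z$ are uniform. Likewise there is a compact set $Z_2\subset Z_1$ of positive measure that consists of uniform density points of $Z_1$. Fix $\epsilon>0$, and let $z',z\in Z_2$ with $s=\|z-z'\|$ small. Below, $\epsilon'$ denotes quantities that tend to $0$ with $\epsilon$.

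Suppose $z'\ll z$. Choose $z''\in Z$ within $\epsilon s$ of $z'$ such that $\tau(z'',z')\ge c\epsilon s$ and $\tau(z'',z)=|z-z''|_{Q_z}+o(s)$. This is possible by \eqref{eq:aplim} at $z'$ and at $z$. Then
\[
c\epsilon s+\tau(z',z)\le|z-z''|_{Q_z}+o(s).
\]
So $z-z'$ lies within $\epsilon s$ of the future cone, and $\tau(z',z)\le|z-z'|_{Q_z}+\epsilon's$. The latter bound is trivial if $z'\not\ll z$.

For the lower bound put $z^0=z$. Choose inductively $z^{j+1}\in Z_1$ within $\epsilon2^{-j}s$ of $z'+2^{-j-1}(z-z')$ such that
\[
\tau(z^{j+1},z^j)\ge2^{-j-1}\big(|z-z'|_{Q_z}-\epsilon's\big).
\]
This is possible by \eqref{eq:aplim} at $z^j$ and the density of $Z_1$ at $z'$. The reverse triangle inequality and continuity give $\tau(z',z)\ge|z-z'|_{Q_z}-\epsilon's$.

This proves (b) on $Z_2$. Since $\xi_1\ge c\|\xi\|$ on the future cone, it also proves (d) on subsets of small diameter. Moreover, $Z_2\cap I(z',z)$ agrees with the part of $Z_2$ in the $Q_z$-diamond from $z'$ to $z$, up to measure $o(s^k)$. By monotonicity of $\Phi$, the part of $\tilde\m$ over $I(z',z)$ is carried by $Y\times\overline B_s(z)$. So (Y) and \eqref{eq:sheet} give (c) as $z'\to z$, at every density point $z$ of $Z_2$. By Egorov's theorem, (c) is uniform on a compact subset of positive measure and small diameter. This subset is the chart.
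\end{proof}

\section{Constancy of the dimension}\label{sec:dim}

By Proposition \ref{prop:chart} and exhaustion, countably many charts cover almost all of $Y$. By Lemma \ref{lem:intrinsic}, they define a dimension function $k:Y\to\{1,\dots,n\}$. It does not change if time is reversed, since we may replace $\Psi$ by $-\Psi$.

Choose Borel functions $k_i$ on $D_i$ with $\m_i|_{\{k_i=j\}}\to\m|_{\{k=j\}}$ in $D$ for all $j$. For example, approximate $k$ in measure by a.e.\ continuous integer valued functions, and compose these with $\phi_i$.

Fix $p\in D$ with any lift, and make it a vertex. Fix an index $a$ with $p_a=p$, put $\delta=\delta_a$, and let $T>\delta$. Consider the rays $\alpha:[0,T+2\delta]\to D_i$ from $p$, with the measure $\n=\cJ(v,\delta)\,dv$. For $s\in[\delta,T+\delta]$, the map $(\alpha,s)\mapsto\alpha(s)\in\cE_a$ is injective. By \eqref{eq:jac}, it carries $\n\otimes ds$ to a measure that is comparable to $\m_i$ on its image.

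\begin{proposition}\label{prop:rays}
For every $h\in(0,T-\delta)$,
\[
(\n\otimes ds)\big\{(\alpha,s):\ \delta\le s\le T-h,\ \ k_i(\alpha(s))\ne k_i(\alpha(s+h))\big\}\to0 .
\]
\end{proposition}

\begin{proof}
{\bf (1)} \emph{A short interval.}
Suppose that the claim fails for $h_0$ along a subsequence. By subdivision, the measure in question is at least $ch$ for all $h=h_0/N$, $N\in\N$. We fix a small such $h$. Its size is determined in step (3).

The increment of $\bar u\circ\alpha$ over a time $h'$ has $(\n\otimes ds)$-integral at most $Ch'$. By Lemma \ref{lem:close}(1), for every compact $E\subset D$,
\begin{equation}\label{eq:cont}
\lim_{h_1\to0}\limsup_{i\to\infty}\sup_{h'\le h_1}(\n\otimes ds)\{\alpha(s)\in E_i,\ \alpha(s+h')\notin E_i\}=0 .
\end{equation}

Let $E^j$ be a finite disjoint union of $j$-charts with first coordinate $\tau_p$. We choose these sets so that they cover $D\cap I^+(p)$ up to a measure much smaller than $h$. Then $k_i=j$ on $E^j_i$, up to measure $o(1)$. Let $\eta=1/(8n)$, and let $h_1<h$ be small. For $j\ne j'$ and a time $s_0$, let $\cA(s_0)$ be the set of rays that spend a fraction at least $1-\eta$ of $[s_0,s_0+h_1]$ in $E^j_i$, and a fraction at least $1-\eta$ of $[s_0+h,s_0+h+h_1]$ in $E^{j'}_i$.

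By \eqref{eq:cont}, along a subsequence there are $j\neq j'$ with $\int\n(\cA(s_0))\,ds_0\ge ch$. By averaging, we find $s_0$ such that $\cA=\cA(s_0)$ satisfies
\begin{equation}\label{eq:A}
\n(\cA)\ge c\Big(h+\int_\Omega f^2d\m_i\Big),\qquad\Omega=D_i\cap\{s_0\le\tau_p\le s_0+3h\}.
\end{equation}
Here $c$ does not depend on $h$. Write $\{j,j'\}=\{k_-,k_+\}$ with $k_-<k_+$. Let $T_-$ and $T_+$ be the corresponding intervals of length $h_1$, and let $T_0=[s_0,s_0+2h]$.

\smallskip\noindent{\bf (2)} \emph{Couplings of nearby rays.}
For small $r\in10^{-\N}$ let
\[
\cR_r=\{(\alpha,\beta)\in\cA\times\cA:\ \alpha(s)\ll\beta(s+r)\text{ for some }s\in T_0\}.
\]
Let $\cC_r$ be the set of probability measures on $\cR_r$ whose marginals are at most $\Lambda\n$, where $\Lambda=2/\n(\cA)$. Let $\cS_i(r)$ and $\pi_r$ be as in Lemma \ref{lem:ent}. We claim that
\begin{equation}\label{eq:upper}
\limsup_{i\to\infty}\cS_i(r)\le(k_--1)\log\tfrac1r+C .
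\end{equation}
Here and in step (4), constants may depend on $h$, but not on $r$.

By \eqref{eq:cont}, there is $s\in T_-$ with the following property. For at least half of the rays in $\cA$, both $\alpha(s)$ and $\alpha(s+r)$ lie in $E_i$ for the same chart $E\subset E^{k_-}$. By (c) and (d), the diamond $I(\alpha(s),\alpha(s+r))$ then has measure at least $cr^{k_-}$.

Draw $\alpha$ uniformly from these rays, and $z$ uniformly from its diamond. Let $\beta$ be a conditionally independent copy of $\alpha$ given $z$. Then $\alpha(s)\ll z\ll\beta(s+r)$, so the law of $(\alpha,\beta)$ is in $\cC_r$. By \eqref{eq:ext}, $z$ ranges over a set of measure at most $Cr$. Hence $\mathcal I(\alpha;\beta)\le\mathcal I(\alpha;z)\le\log(Cr^{1-k_-})$. This proves \eqref{eq:upper}.

We may assume that all $\cS_i(r)$ converge. They are bounded from below, and $\cC_r\subset\cC_{10r}$. By \eqref{eq:upper} and Lemma \ref{lem:ent}(1), there are arbitrarily small $r$ such that
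\begin{equation}\label{eq:KL}
\Ent(\pi_r|\pi_{10r})\le3n\quad\text{for large }i .
\end{equation}

\smallskip\noindent{\bf (3)} \emph{Nearby rays stay chronologically related.}
Let $\sigma$ be uniformly distributed in $[2r,3r]$, independently of $(\alpha,\beta)$. Put $x=\alpha(s)$, $y=\beta(s+\sigma)$ and $\ell(s)=\tau(x,y)$. Let $P$ be the image of $\pi_{10r}\otimes ds|_{T_0}\otimes d\sigma/r$ under the map $(x,y)$, restricted to $\{\tau\ge r/2\}$. Its mass is at most $2h$. If $\rho$ is the density of $\pi_{10r}$, then the density of $P$ is at most $C\rho(\alpha,\beta)/r$.

This density is $C\Lambda$-balanced. Indeed, if $x\ll z\ll y$, then $s$ and $s+\sigma$ lie within $3r$ of $\tau_p(z)$. Consider the rays of $\cA$ that contain such an $x\ll z$, and those that contain such a $y\gg z$. They form a rectangle in $\cR_{10r}$. We apply Lemma \ref{lem:ent}(2) to it, and integrate over a time interval of length $3r$.

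The function $\ell$ is locally Lipschitz where it is positive. By the first variation formula, $\ell'$ is a.e.\ the difference of the values of $d\tau_p(\dot\gamma_{xy})$ at $y$ and at $x$. By Proposition \ref{prop:time}(4), replacing $\tau_p$ by $u_a$ causes an error $o(1)$ in $L^1(P)$ as $i\to\infty$. By Lemma \ref{lem:straight}, the resulting difference is at most $C(F+B_a\min\{1,F^2\})$ in absolute value. Lemma \ref{lem:seg}, the Cauchy--Schwarz inequality and \eqref{eq:A} give
\[
\int F^2\,dP\le Cr^2,\qquad\int|\ell'|\,dP\le C(\sqrt h+r)\,r+o(1),
\]
with $C$ independent of $h$.

So, under $\pi_{10r}$, the variation of $\max\{\ell,r/2\}$ on $T_0$ exceeds $r/2$ with probability at most $C(\sqrt h+r)+o(1)$. By \eqref{eq:KL} and \eqref{eq:ent}, the probability of this event under $\pi_r$ is at most $\eta$, provided $h$ was chosen small enough. If $(\alpha,\beta)\in\cR_r$, then $\ell>r$ at some time in $T_0$. Hence, with $\pi_r$-probability at least $1-\eta$, we have $\ell\ge r/2$ on all of $T_0$.

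\smallskip\noindent{\bf (4)} \emph{The contradiction.}
Now let $(\alpha,\beta)$ have law $\pi_r$, and let $s$ be uniform in $T_+$. By \eqref{eq:upper},
\[
\Ent(x,y)\le\cS_i(r)+\log\tfrac1r+C\le k_-\log\tfrac1r+C .
\]
With probability at least $1-3\eta-3r/h_1$ we have $\tau(x,y)\ge r/2$ and $x,y\in E_i^{k_+}$. On this event $F(x,y)$ tends to $0$ in probability as $r\to0$, by step (3) and \eqref{eq:KL}. Each $G_{bb'}(y)$ is bounded in probability. So, by Lemma \ref{lem:close}(2), the distance between $\phi_i(x)$ and $\phi_i(y)$ tends to $0$ in probability.

Thus, for small $r$, the following holds with probability at least $1-4\eta$: the points $x,y$ lie in $E_i$ for the same chart $E\subset E^{k_+}$, $\tau(x,y)\ge r/2$, and $\tau_p(y)-\tau_p(x)\le3r$. By (a) and (d), the set of such pairs has measure at most $Cr^{k_+}$ for large $i$. Then \eqref{eq:ent} gives
\[
(1-4\eta)\,k_+\log\tfrac1r\le k_-\log\tfrac1r+C .
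\]
Since $(1-4\eta)k_+\ge k_-+\frac12$, this is false for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
It remains to show that $k$ is a.e.\ constant. Let $O,O'\Subset D$ be open sets with $\tau\ge\sigma>0$ on $O\times O'$. Let $x$ and $y$ range over their preimages, and let $t\in[\frac13,\frac23]$.

For every convergent sequence of points $x$, the measure of the set of $(y,t)$ with $k_i(y)\ne k_i(\gamma_{xy}(t))$ tends to $0$. To see this, discard the points $y\notin\cE(x,3\delta)$. By \eqref{eq:ext}, they have measure at most $C\delta/\sigma$. To the remaining points apply Proposition \ref{prop:rays}, for the finitely many relevant $T\in\delta\N$, and integrate over $h$. Finally let $\delta\to0$.

By compactness, this convergence is uniform in $x$. By time reversal, the same holds for the set where $k_i(x)\ne k_i(\gamma_{xy}(t))$. So the measure of the pairs with $k_i(x)\ne k_i(y)$ tends to $0$. Hence $k(x)=k(y)$ for a.e.\ $(x,y)\in O\times O'$. By (Y), every point has a neighborhood $O$ of this kind with $\m(O')>0$. So $k$ is locally a.e.\ constant, and $Y$ is connected.
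\end{proof}

\section{Volume convergence}\label{sec:vol}

\begin{proof}[Proof of Theorem \ref{th:2}]
Take any subsequence along which $V_i\to V\in[0,\infty]$. The charts from Proposition \ref{prop:chart} cover almost all of $Y$. If $k<n$, they give $V=0$. If $k=n$, they give $V=1/\theta$ almost everywhere. By Lemma \ref{lem:intrinsic}, $k$ and $\theta$ do not depend on the subsequence. So the whole sequence converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
{\bf (1)} We work in small causally convex subsets of convex normal neighborhoods of $Y$. There, if $x_i\to x$, $y_i\to y$ and $x\ll y$, then $\gamma_{x_iy_i}(t)\to\gamma_{xy}(t)$ for $0<t<1$. Indeed, $\gamma_{xy}(t)$ is determined by its time separations from $x$ and $y$.

Let $O$ be a neighborhood of $x$. For small $t$, contraction towards $x$ maps a neighborhood $O'$ of $y$ into $O$. By \eqref{eq:mcp}, $\vol(\phi_i^{-1}O')\le C\vol(\phi_i^{-1}O)$. The same holds if $y\ll x$. Since $Y$ is connected, this inequality holds for every compact $O'$ and every nonempty open $O$.

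We normalize by the volume over one relatively compact open set. Then every subsequence has a further subsequence with $M_i\to(Y,\tau,\m)$ for some $\m$. It suffices to prove the claim along this subsequence.

\smallskip\noindent{\bf (2)} We show that $\m$ is absolutely continuous; compare \cite{CM16}. Let $\Gamma_p(x)$ be the midpoint of $p$ and $x$. By \eqref{eq:mcp}, locally $(\Gamma_p)_\sharp(\m|_{I^\pm(p)})\le C\m$. Let $Z$ be a small compact $\vol_Y$-null set. Then $\m(Z)\le C\m(\Gamma_pZ)$ for all $p$ in an open set in the past of $Z$. For fixed $y$, the map $p\mapsto\Gamma_p^{-1}(y)$ is the geodesic reflection in $y$, which is a diffeomorphism. By Fubini's theorem, $\int\m(\Gamma_pZ)\,d\vol_Y(p)=0$. Hence $\m(Z)=0$.

\smallskip\noindent{\bf (3)} Write $\m=\varrho\vol_Y$. The coordinates of the charts in Theorem \ref{th:1} are locally Lipschitz. Let $y$ be a density point of a chart, and a Lebesgue point of $\varrho$ with $\varrho(y)>0$. Let $x\to y$ within the chart, asymptotically along a past timelike direction. Then $\|\xi\|\le C\tau(x,y)$, and (c) gives
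\[
(\varrho(y)\,\omega_d+o(1))\,\tau(x,y)^d=\m(I(x,y))=(\theta(y)\,\omega_k+o(1))\,\tau(x,y)^k .
\]
So $d=k\le n$, and $\varrho=\theta$ holds $\m$-almost everywhere. If $d<n$, then $V_i\to0$ by Theorem \ref{th:2}.

If $d=n$, the same theorem gives $\vol_{M_i}\to\vol_Y|_A$, where $A=\{\varrho>0\}$. Locally, each $\Gamma_p$ maps $A\cap I^\pm(p)$ into $A$, up to a null set. So it maps density points of $A$ to density points of $A$. Of two nearby chronologically related points, each is the image of the other under some $\Gamma_p$. Since $Y$ is connected, every point is a density point of $A$. Hence $\vol_{M_i}\to\vol_Y$.
\end{proof}

\end{document}
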